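# Cusp Area, Volume and Exceptional Dehn Filling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gordon conjectured that, with four exceptions, a hyperbolic knot manifold $M$ has at most seven exceptional slopes, and that any two of them have distance at most $5$. We prove the conjecture for every $M$ of volume at least $8$, and its distance bound for every $M$ of volume at least $5.5$. No hypothesis is placed on the fillings, so the case of two small Seifert fillings is included. The proof compares two applications of the Gauss–Bonnet theorem, one to the boundary of an expanding cusp neighbourhood and one to a singular punctured surface associated to an exceptional slope. It does not use a computer.

## 1. Introduction

By a *hyperbolic knot manifold* we mean a compact, connected, orientable $3$-manifold $M$ with torus boundary whose interior has a complete hyperbolic metric of finite volume. A slope $\alpha$ on $\partial M$ is *exceptional* if the Dehn filling $M(\alpha)$ is not hyperbolic. Write $\mathcal E(M)$ for the set of exceptional slopes, $\Delta(\alpha,\beta)$ for the geometric intersection number of two slopes, and $\Delta(\mathcal E(M))$ for its maximum over pairs of exceptional slopes.

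Lackenby and Meyerhoff [LM] proved that $\#\mathcal E(M)\le 10$ and $\Delta(\mathcal E(M))\le 8$. The remaining part of Gordon's conjecture ([Go1], [BGZ1, Conjecture 1.1]) is the following.

**Conjecture 1.1** (Gordon). *Unless $M$ is one of four specific fillings of the Whitehead link exterior, $\Delta(\mathcal E(M))\le 5$ and $\#\mathcal E(M)\le 7$.*

Topological work on the conjecture treats one pair of filling types at a time. Gordon [Go2] settled the distance bound for two toroidal fillings. Boyer, Gordon and Zhang [BGZ1], [BGZ2], [BGZ3] settled it for a toroidal filling and a Seifert filling, except when $M$ is a punctured-torus bundle or semi-bundle whose fibre has at least three punctures. These arguments start from an embedded essential surface in one of the fillings, and so do not apply when both fillings are atoroidal Seifert manifolds. The conjecture has also been verified for the fillings of certain chain links [MP], [Ro] and for manifolds built from at most nine ideal tetrahedra [Du].

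Geometric work starts from the $6$-theorem of Agol [Ag1] and Lackenby [La], which gives $\Delta(\mathcal E(M))\le 36/A$, where $A$ is the area of the maximal cusp torus. Agol [Ag2] showed that $A\le 6$ forces a bound on the volume, and deduced that only finitely many $M$ have $\Delta(\mathcal E(M))>5$. His volume bound comes from a compactness argument. He gives an algorithm for finding it, but no value. Gabai, Haraway, Meyerhoff, Thurston and Yarmola [GHMTY] showed by a computer search that $A>5.24$ unless $M$ is a filling of one of sixteen manifolds. Outside these families this gives $\Delta(\mathcal E(M))\le 6$ and $\#\mathcal E(M)\le 8$, each one more than the conjectured bound. They also proved that only the figure eight knot exterior has nine or more exceptional slopes.

We prove the conjecture outside an explicit range of small volumes.

**Theorem 1.2.** *Let $M$ be a hyperbolic knot manifold.*

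1. *If $\operatorname{vol}(M)\ge 5.5$, then $\Delta(\mathcal E(M))\le 5$.*
2. *If $\operatorname{vol}(M)\ge 8$, then $\Delta(\mathcal E(M))\le 4$ and $\#\mathcal E(M)\le 6$.*

*In particular, Conjecture 1.1 holds whenever $\operatorname{vol}(M)\ge 8$.*

Both parts need some volume hypothesis. The four manifolds in Conjecture 1.1 violate the conclusion of (1). Fillings of the $(-2,3,8)$ pretzel link exterior, with volumes tending to $3.66\ldots$, have exceptional slopes at distance $5$ (see [Ag2]). We do not settle the conjecture for the manifolds of smaller volume, of which there are infinitely many.

Several ideas in the proof come from earlier work. The threshold $2\pi$ for the cusp area is due to Agol [Ag2], who derived it from the density theorem for Kleinian groups and a paradoxical decomposition. He also used the isoperimetric inequality of Lemma 4.2 to bound volume. Following the topology of an expanding cusp neighbourhood is the idea behind Mom technology [GMM]. The surfaces of §5 are those of [Ag1] and [La], and the use of the second largest horoball to sharpen the $6$-theorem is due to [LM].

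There are two new ingredients. The first is a Gauss–Bonnet inequality for the level surfaces of the cusp, which converts a shortage of cusp area into an explicit volume bound. The second is a refinement of the $6$-theorem that counts how often a slope passes over each horoball.

## 2. Conventions and statement of the main result

Write $\operatorname{int}(M)=\mathbb H^3/\Gamma$, with $\mathbb H^3=\{(z,t):z\in\mathbb C,\ t>0\}$. The maximal cusp lifts to a family of horoballs with disjoint interiors, which we call *the horoballs*. We assume that $B_\infty=\{t\ge1\}$ is one of them. Its stabiliser is a lattice $\Lambda\subset\mathbb C$. Set $T=\mathbb C/\Lambda$ and $A=\operatorname{area}(T)$.

A slope $\alpha$ is a primitive vector of $\Lambda$, up to sign. Let $\ell(\alpha)$ be its length and $L(\alpha)=\ell(\alpha)/\sqrt A$ its *normalised length*. Our main result is the following.

**Theorem 2.1.** *Let $\alpha$ be an exceptional slope on a hyperbolic knot manifold $M$.*

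1. *If $L(\alpha)^2\ge 6$, then $\operatorname{vol}(M)<5.5$.*
2. *If $L(\alpha)^2\ge 5$, then $\operatorname{vol}(M)<8$.*

**Proof of Theorem 1.2.** The parallelogram spanned by $\alpha$ and $\beta$ has area $\Delta(\alpha,\beta)A$, so $\Delta(\alpha,\beta)\le L(\alpha)L(\beta)$. The distance bounds therefore follow from Theorem 2.1. Distinct slopes at distance at most $4$ have distinct images in the projective line over $\mathbb Z/5$, which has six points (cf. [Ag1, Lemma 8.2]). ♦

For $w>0$ set
$$\mathcal V(w)=\pi+\pi\log(\pi/w).$$
This function is decreasing. Along the way we obtain an explicit form of [Ag2, Theorem 3.2] for knot manifolds.

**Theorem 2.2.** *If $A<2\pi$, then $\operatorname{vol}(M)\le\mathcal V(2\pi-A)$.*

Section 3 records what we need about horoballs. In §4 we prove Theorem 2.2 and a refinement in which each further large horoball improves the estimate. Sections 5 and 6 associate to an exceptional slope a closed polygon in $T$, whose length is bounded in terms of the same horoballs. The two estimates are compared in §7.

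## 3. Horoballs and the Ford domain

The *$\lambda$-length* of two horoballs at distance $d$ is $e^{d/2}\ge1$. A horoball other than $B_\infty$ has a *centre* $z\in\mathbb C$ and Euclidean diameter $r^2\le 1$. We call $r$ the *radius* of the centre. The $\lambda$-length from this horoball to $B_\infty$ is $1/r$, and the plane equidistant from the two is the hemisphere of radius $r$ about $z$. Two horoballs with centres $z,z'$ of radii $r,r'$ have $\lambda$-length $|z-z'|/rr'$. Hence
$$|z-z'|\ge rr'.\tag{3.1}$$

No element of $\Gamma$ interchanges two horoballs, since such an element would have a fixed point. Thus each $\Gamma$-orbit of pairs of horoballs contributes exactly two centres to $T$, and they have equal radii. List these radii, one for each pair of centres, as
$$1=r_1\ge r_2\ge r_3\ge\cdots.$$

We use one further fact, which goes back to Cao and Meyerhoff.

**Lemma 3.1** ([GMM, Corollary 3.3], [LM, Lemma 3.1]). *If $r_2<1$, no three horoballs are mutually tangent.*

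Define $\theta\in[\pi/6,\pi/4]$ by $2\sin\theta=\min\{1/r_2,\sqrt2\}$, and set
$$\mu=\cos\theta,\qquad \rho_j=\sqrt{\max\{r_j^2-\mu^2,\,0\}}.$$
When $r_j>\mu$, a hemisphere of radius $r_j$ meets the plane $t=\mu$ in a circle of radius $\rho_j$. Direct calculation gives
$$\rho_1=\sin\theta,\qquad \rho_2=\frac1{2\sin\theta}-\sin\theta=\frac{\cos2\theta}{2\sin\theta}.\tag{3.2}$$
If $r_2>\mu$, then $r_2=1/(2\sin\theta)$ and $\mu/r_2=\sin2\theta$. Otherwise $\theta=\pi/4$.

**Lemma 3.2.**

1. *If $j\ge2$ and $r_j>\mu$, then $\rho_j\le r_j-\sin\theta$ and $2\rho_j\le r_j^2$.*
2. *The open discs in $\mathbb C$ of radius $\rho_j$ about the centres of radius $r_j>\mu$ are pairwise disjoint.*

**Proof.** We have $r_j-\rho_j=\mu^2/(r_j+\rho_j)\ge r_2-\rho_2=\sin\theta$. Since $\sin\theta\ge\frac12$, it follows that $2\rho_j\le2r_j-1\le r_j^2$.

For (2), suppose first that $i,j\ge2$. Then $\rho_i+\rho_j\le r_i+r_j-1\le r_ir_j$. Also $\rho_1+\rho_j\le r_j$. In both cases (3.1) shows that the discs are disjoint.

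It remains to consider two centres of index $1$, at distance $d$ say. Their horoballs have $\lambda$-length $d$, so $1/d$ is one of the $r_j$. By Lemma 3.1, $d\ge1/r_2\ge2\rho_1$. ♦

Let $H:T\to(0,1]$ be the height of the upper envelope of the hemispheres. The *Ford domain* is
$$\mathcal F=\{(z,t)\in T\times(0,\infty):t\ge H(z)\}.$$
It has finitely many faces, and $\operatorname{int}(M)$ is obtained by gluing them in pairs. The height $t$ on $\mathcal F$ descends to a function $u$ on $\operatorname{int}(M)$. Namely, $-\log u$ is the signed distance to the nearest horoball. Integrating along vertical lines gives
$$\operatorname{vol}(M)=\int_T\frac{1}{2H^2}.\tag{3.3}$$

## 4. Level surfaces and volume

For $0<s<1$ set $U_s=\{u\le s\}$ and $\Sigma_s=\{u=s\}$. The region $\{H<s\}\subset T$ is the complement of the closed discs of radius $\sqrt{r^2-s^2}$ about the centres of radius $r\ge s$. Let $a(s)$ be its Euclidean area. Its boundary is a union of circular arcs. Let $\Theta(s)$ be the sum of the angles that these arcs subtend at their centres.

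Call $s$ *regular* if it is not the height of a vertex of $\mathcal F$, nor of the top of a hemisphere or semicircle containing a face or an edge of $\mathcal F$. All but finitely many values are regular.

As $s$ increases, an arc of radius $\rho$ moves towards its centre at speed $s/\rho$. Hence $a'(s)=s\,\Theta(s)$ at regular values. Since $a$ is continuous and tends to $A$ as $s\to1$,
$$a(s)=A-\int_s^1t\,\Theta(t)\,dt.\tag{4.1}$$

**Lemma 4.1.** *If $s$ is regular, then $\Sigma_s=\partial U_s$ is a closed surface, possibly empty. If one of its components has genus at least $2$, then $\Theta(s)\ge4\pi$.*

**Proof.** Near a point $x\in\Sigma_s$, the set $U_s$ is the complement of finitely many enlarged open horoballs whose boundaries pass through $x$. These horoballs remain equidistant along the open cell of $\mathcal F$ containing $x$. Since $s$ is regular, the height is not critical on this cell at $x$. So there is a direction at $x$ which leads away from all of these horoballs. The tangent cone of $U_s$ at $x$ is therefore a convex polyhedral cone with non-empty interior. Thus $\Sigma_s$ is a surface near $x$, and its total angle $\omega_x$ at $x$ is at most $2\pi$.

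The surface $\Sigma_s$ is obtained from the flat region $\{H\le s\}\times\{s\}$ by gluing boundary arcs in pairs. The region lies outside the circles, so an arc subtending an angle $\phi$ has total geodesic curvature $-\phi$.

Let $\Sigma$ be a component of $\Sigma_s$, and let $\Theta_\Sigma\ge 0$ be the contribution of its arcs to $\Theta(s)$. The Gauss–Bonnet theorem gives
$$2\pi\chi(\Sigma)=-\Theta_\Sigma+\sum_{x}(2\pi-\omega_x),$$
where the sum is over the vertices of $\Sigma$. Hence $\Theta_\Sigma\ge-2\pi\chi(\Sigma)$. ♦

**Lemma 4.2.** *If $s$ is regular and each component of $\Sigma_s$ is a sphere or a torus, then*
$$\operatorname{vol}(U_s)\le\tfrac12\operatorname{area}(\Sigma_s)=\frac{a(s)}{2s^2}.$$

**Proof.** The set $\{u>s\}$ is connected and contains the closed maximal cusp. The image of its fundamental group in $\Gamma$ is therefore non-abelian, and so no component $\Sigma$ of $\Sigma_s$ is boundary parallel.

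Since $M$ is irreducible and atoroidal, $\Sigma$ bounds a compact region $R$ which is a solid torus or lies in a ball. This region misses $\{u>s\}$, so it is a component of $U_s$. Every component of $U_s$ arises in this way.

The image of $\pi_1(R)$ in $\Gamma$ is cyclic, so $R$ lifts to the quotient of $\mathbb H^3$ by a cyclic group. After conjugation, this group fixes $\infty$. The vector field $-t\,\partial_t$ is invariant under the group, has unit length, and has divergence $2$. Hence $2\operatorname{vol}(R)\le\operatorname{area}(\partial R)$. ♦

Set
$$S=\sum_{j\ge3}\rho_j^2,\qquad \delta=2\pi(1+\rho_2^2)+\pi S-A.$$

**Proposition 4.3.** *If $\delta>0$, then $\operatorname{vol}(M)\le\mathcal V(\delta\sin^22\theta)$.*

**Proof of Theorem 2.2 and Proposition 4.3.** Let $t\in(\mu,1)$ be regular. By Lemma 3.2, the discs at height $t$ are disjoint. Hence $\Sigma_t$ is connected of genus at least $2$, and
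$$\Theta(t)=4\pi\cdot\#\{j:r_j>t\}.\tag{4.2}$$

Let $s_*$ be the supremum of the regular values $s$ to which Lemma 4.2 applies. Since $\Sigma_s$ is empty for small $s$, we have $0<s_*\le\mu$. By Lemma 4.1, $\Theta(t)\ge4\pi$ for every regular $t\in(s_*,1)$.

If Lemma 4.2 applies to $s$, then by (3.3)
$$\operatorname{vol}(M)=\int_{\{H\ge s\}}\frac1{2H^2}+\frac{a(s)}{2s^2}+\operatorname{vol}(U_s)\le\int_s^1\frac{\Theta(t)}{2t}\,dt+\frac{a(s)}{s^2}.$$
Let $s$ tend to $s_*$, put $y=s_*^2$, and substitute (4.1). This gives
$$\operatorname{vol}(M)\le\frac Ay-\int_{s_*}^1\Big(\frac ty-\frac1{2t}\Big)\Theta(t)\,dt.\tag{4.3}$$
The weight in parentheses is at least $t/2y>0$, so we may replace $\Theta$ by any lower bound. Using $\Theta\ge4\pi$ gives
$$\operatorname{vol}(M)\le2\pi-\pi\log y-\frac{2\pi-A}{y}.\tag{4.4}$$
For $w>0$, the function $2\pi-\pi\log y-w/y$ has maximum $\mathcal V(w)$, attained at $y=w/\pi$. This proves Theorem 2.2.

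By (4.2), each $j\ge2$ with $r_j>\mu$ adds a further $4\pi$ to our lower bound for $\Theta$ on $(\mu,r_j)$. For $j=2$ this changes the right side of (4.4) by
$$-\frac{2\pi\rho_2^2}{y}-\pi\log\sin^22\theta,$$
an expression which vanishes when $r_2\le\mu$. For $j\ge3$, the lower bound $t/2y$ for the weight shows that the change is at most $-\pi\rho_j^2/y$. Therefore
$$\operatorname{vol}(M)\le2\pi-\pi\log y-\frac\delta y-\pi\log\sin^22\theta\le\mathcal V(\delta\sin^22\theta).\qquad ♦$$

## 5. The surface associated to an exceptional slope

The next lemma is implicit in the proofs of the $6$-theorem. We include a proof of the form we need.

**Lemma 5.1.** *Let $\alpha$ be exceptional. There are a compact, connected, orientable surface $F$ with $\chi(F)<0$ and a map $f:(F,\partial F)\to(M,\partial M)$ such that*

1. *no essential embedded arc in $F$ is mapped to a path homotopic, rel endpoints, into $\partial M$;*
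2. *at least $-\chi(F)$ components of $\partial F$ are mapped to non-zero multiples of $\alpha$.*

**Proof.** Write $Y=M(\alpha)=M\cup V$, where $V$ is the filling solid torus. Consider maps $g:(Z,\partial Z)\to(Y,\partial M)$ of the following four kinds.

- (a) $Z$ is a disc and $g|\partial Z$ is essential in $V$.
- (b) $Z$ is a sphere and $g$ is essential.
- (c) $Z$ is an annulus, its boundary curves are essential in $V$, and a spanning arc is not homotopic in $Y$, rel endpoints, into $V$.
- (d) $Z$ is a torus and $g$ is $\pi_1$-injective.

If there is no map of kind (a), then $\pi_1(V)$ injects into $\pi_1(Y)$. If there is also none of kind (b), then $Y$ is irreducible with infinite fundamental group. In that case geometrisation provides a map of kind (d), since $Y$ is not hyperbolic. Work with the first kind that occurs.

By transversality we may assume that there are disjoint discs $D_1,\dots,D_n\subset\operatorname{int}(Z)$ with $g(D_i)\subset V$, such that $g$ maps $F=Z\setminus\bigcup\operatorname{int}(D_i)$ into $M$. Choose $g$ and the discs so that $n$ is minimal, and let $f=g|F$. Each $\partial D_i$ is mapped to a multiple of $\alpha$, which is non-zero by minimality. Since $-\chi(F)=n-\chi(Z)\le n$, assertion (2) holds.

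Suppose that an arc $c$ violates (1). After a homotopy, a neighbourhood $N(c)$ is mapped into $\partial M$. There are three cases.

*The arc $c$ joins distinct components of $\partial F$.* If it joins two of the discs, merge them along $N(c)$. If it joins $D_i$ to $\partial Z$, remove $D_i\cup N(c)$ from $Z$. Both operations reduce $n$. The arc cannot join two components of $\partial Z$, by the definition of kind (c).

*Both ends of $c$ lie on one component of $\partial Z$.* In kind (a), the arc divides $Z$ into two discs, each containing some $D_i$, and one of them is again of kind (a). In kind (c), the arc cuts off a disc containing some $D_i$. The boundary of this disc is null-homotopic in $Y$, hence in $V$, so we may discard it. Again $n$ is reduced.

*Both ends of $c$ lie on $\partial D_i$.* Then $Q=D_i\cup N(c)$ is an annulus mapped into $V$. Since $c$ is essential, any disc component of $Z\setminus\operatorname{int}(Q)$ contains another $D_j$.

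Suppose first that there is such a disc component $E$. If $g|\partial E$ is essential in $V$, then $E$ is of kind (a) and has fewer than $n$ discs, contrary to our choices. So $g|\partial E$ is null-homotopic in $V$. In kinds (a), (c) and (d), redefine $g$ to map $E\cup Q$ into $V$. In kind (b), surger along $Q$ using discs in $V$, and keep a resulting sphere which is essential. In each case $n$ is reduced.

Otherwise $Q$ is essential in $Z$. In kind (c), removing $Q$ leaves two annuli with fewer discs, one of which is of kind (c). In kind (d), it leaves an annulus of kind (c), since otherwise $g_*\pi_1(Z)$ would be cyclic. These conclusions also contradict our choices, so (1) holds.

Finally, $F$ is not a sphere or a disc, because $M$ is aspherical with incompressible boundary. It is not an annulus, by (1) and the malnormality of $\Lambda$ in $\Gamma$. It is not a torus, because a rank two abelian subgroup of $\Gamma$ is peripheral and so has cyclic image in $\pi_1(Y)$. Thus $\chi(F)<0$. ♦

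## 6. The polygon associated to an exceptional slope

Set
$$\psi(\rho)=\rho-\mu\arctan(\rho/\mu).$$
A *marked polygon* is a closed polygonal path in $T$ in which some vertices are marked, each marked vertex lying at a centre of radius greater than $\mu$. If a marked vertex $v$ lies at a centre of radius $r_j$, write $\rho(v)=\rho_j$.

**Proposition 6.1.** *Let $\alpha$ be exceptional. There is a marked polygon representing a non-zero multiple of $\alpha$, of length $P$ say, with the following properties.*

1. *$P\le2\pi\mu+2\sum_v\psi(\rho(v))$, where $v$ runs over the marked vertices.*
2. *If two marked vertices lie at the same point of $T$, then neither of the two loops into which they divide the polygon is null-homotopic.*
3. *$P\le6$.*

**Proof.** Let $F$ and $f$ be as in Lemma 5.1. An essential embedded arc $c$ in $F$ determines a pair of distinct horoballs, up to the action of $\Gamma$. Let $\lambda_M(c)\ge1$ be their $\lambda$-length. Call $c$ *short* if $\lambda_M(c)<1/\mu$, and note that $1/\mu\le\sqrt2$. Choose an ideal triangulation $\tau$ of $\operatorname{int}(F)$ with as many short edges as possible.

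*Step 1: a hyperbolic structure.* Each triangle of $\tau$ determines three distinct horoballs, and hence an ideal triangle in $\mathbb H^3$ with a horocycle at each vertex. Glue these triangles so that the horocycles match. The result is a complete hyperbolic structure $X$ on $\operatorname{int}(F)$ with a chosen horocycle at each cusp, as in [Pe]. Write $\lambda_X$ for $\lambda$-lengths in $X$.

The straightened map from the universal cover of $X$ to $\mathbb H^3$ is isometric on each triangle. It is therefore $1$-Lipschitz, and it does not increase the signed distance to corresponding horoballs. Hence $\lambda_X(c)\ge\lambda_M(c)$ for each essential embedded arc $c$, with equality on the edges of $\tau$.

If two geodesics between cusps cross, the Ptolemy relation [Pe] expresses the product of their $\lambda$-lengths as $\lambda_1\lambda_3+\lambda_2\lambda_4$, where the $\lambda_i$ belong to the sides of the quadrilateral they span. A geodesic of least $\lambda$-length is therefore embedded. It follows that all $\lambda$-lengths in $X$ are at least $1$.

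The same relation now shows that the geodesics with $\lambda_X<1/\mu$ are embedded and pairwise disjoint. They are short, and they include the short edges of $\tau$. Since they extend to an ideal triangulation, the choice of $\tau$ implies that they are all edges of $\tau$.

*Step 2: a cusp with a small cell.* Divide $X$ into the Voronoi cells of its chosen cusp neighbourhoods. The total area is $-2\pi\chi(F)$. By Lemma 5.1(2), some cusp that maps to a non-zero multiple of $\alpha$ has a cell of area at most $2\pi$.

Place this cusp at $\infty$ in the upper half-plane, with its horocycle at height $1$. Let $P$ be the length of the horocycle in $X$. The cell is the region above the upper envelope $h$ of a family of semicircles, one for each other cusp $q$ of the universal cover. The semicircle of $q$ is centred at $q$ and has radius $r(q)=1/\lambda_X(\infty,q)\le1$. Thus $\int_0^Pdx/h\le2\pi$.

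A semicircle of radius $r>\mu$, with $\rho=\sqrt{r^2-\mu^2}$, satisfies
$$\int_{-\rho}^{\rho}\Big(1-\frac{\mu}{\sqrt{r^2-x^2}}\Big)dx=2\psi(\rho).$$
Integrating the inequality $1\le\mu/h+\max\{1-\mu/h,0\}$ over a period gives
$$P\le2\pi\mu+2\sum_q\psi\Big(\sqrt{r(q)^2-\mu^2}\Big),\tag{6.1}$$
where $q$ runs over the cusps in one period with $r(q)>\mu$. By Step 1, each such $q$ is joined to $\infty$ by an edge of $\tau$.

Arrange that the straightened map sends our cusp to the centre of $B_\infty$. The triangles of $\tau$ at the cusp then map isometrically to vertical triangles. These project to a closed polygon in $T$ of length $P$, which represents a non-zero multiple of $\alpha$. A cusp $q$ in (6.1) gives a vertex of this polygon at a centre of radius $r(q)$. Mark these vertices. Then (6.1) is assertion (1).

*Step 3: removing null-homotopic loops.* Call the part of the polygon between consecutive marked vertices a *step*. The chosen horoballs of $X$ have disjoint interiors, so by the planar version of (3.1) each step has length greater than $\mu^2\ge\frac12$. On the other hand,
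$$2\psi(\rho(v))\le2(\sin\theta-\theta\cos\theta)\le\tfrac23\theta^3<\tfrac12.$$

If (2) fails, delete a null-homotopic loop, keeping one of the two marked vertices at its ends. This removes equal numbers of steps and marked vertices, so (1) is preserved. After finitely many deletions, (2) holds.

The two ends of a step now lift to distinct centres in $\mathbb C$. By Lemma 3.2(2), $2\sum_v\rho(v)\le P$. The function $\psi(\rho)/\rho$ is increasing and equals $1-\theta\cot\theta$ at $\rho_1=\sin\theta$. So (1) gives
$$P\le2\pi\cos\theta+(1-\theta\cot\theta)P.$$
Hence $P\le2\pi\sin\theta/\theta\le6$, because $\theta\ge\pi/6$. ♦

The bound $2\pi\sin\theta/\theta$ is the one in [LM, Theorem 4.1] when $r_2\ge1/\sqrt2$. To go further, we use the fact that a polygon which returns to a centre must make a detour.

Let $m$ be the largest number of marked vertices lying at one point of $T$, and set $m=1$ if there are no marked vertices. We call $m$ the *multiplicity* of the polygon. Each $r_j$ accounts for two centres, so Proposition 6.1(1) gives
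$$P\le2\pi\mu+4m\sum_j\psi(\rho_j).\tag{6.2}$$

**Lemma 6.2.** *Suppose that $N=L(\alpha)^2\ge5$. Then*
$$P^2\ge\begin{cases}NA&\text{if }m=1,\\ (N+4/N)A&\text{if }m=2,\\ (N+16/N)A&\text{if }m\ge3.\end{cases}$$

**Proof.** Write $\ell=\ell(\alpha)$, so that $\ell^2=NA$. The first case is the inequality $P\ge\ell$. If $P\ge2\ell$, all three inequalities hold. We may therefore assume that $P<2\ell$, that the polygon represents $\alpha$, and that $m\ge2$.

The $m$ marked vertices at one point divide the polygon into loops with classes $\gamma_1,\dots,\gamma_m\in\Lambda$, whose sum is $\alpha$. By Proposition 6.1(2), no $\gamma_i$ is $0$ or $\alpha$. No $\gamma_i$ is any other multiple of $\alpha$, since $P\ge|\gamma_i|+|\alpha-\gamma_i|$.

The component of $\gamma_i$ perpendicular to $\alpha$ is therefore $k_iA/\ell$, where the $k_i$ are non-zero integers with sum $0$. The sum $K=\sum|k_i|$ is even and at least $m$. So $K\ge2$, and $K\ge4$ if $m\ge3$. By the triangle inequality,
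$$P^2\ge\Big(\sum|\gamma_i|\Big)^2\ge\ell^2+K^2A^2/\ell^2=(N+K^2/N)A.\qquad ♦$$

## 7. Proof of Theorem 2.1

Let $\alpha$ be exceptional with $L(\alpha)^2\ge n$, where $n$ is $5$ or $6$. Take the polygon of Proposition 6.1. Since
$$\mathcal V(2\pi-4.8)=5.4994\ldots<5.5\qquad\text{and}\qquad\mathcal V(0.677)=7.96\ldots<8,$$
it suffices to prove that $\operatorname{vol}(M)\le\mathcal V(w)$, where
$$w\ge2\pi-4.8\ \text{ if }n=6,\qquad w\ge0.677\ \text{ if }n=5.\tag{7.1}$$
The functions $N+4/N$ and $N+16/N$ are increasing for $N\ge5$, so Lemma 6.2 remains true with $n$ in place of $N$.

### 7.1. Proof when $m\ge3$

Lemma 6.2 and the bound $P\le6$ give $A\le36/8.2<4.8$. Now apply Theorem 2.2. ♦

### 7.2. Reduction to one variable when $m\le2$

Set $c_1=n$ and $c_2=n+4/n$, so that $A\le P^2/c_m$. We first show that the horoballs with $j\ge3$ contribute at least as much to Proposition 4.3 as they cost in (6.2).

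**Lemma 7.1.** *If $j\ge2$, then $\psi(\rho_j)\le0.187\,\rho_j^2$.*

**Proof.** We may assume that $\rho_j>0$. Write $\rho_j=r_j\sin\phi$ and $\mu=r_j\cos\phi$. Lemma 3.2(1) gives $2\sin\phi\le r_j\le1$. Hence $\phi\le\pi/6$ and
$$\frac{\psi(\rho_j)}{\rho_j^2}=\frac{\sin\phi-\phi\cos\phi}{r_j\sin^2\phi}\le\frac{\sin\phi-\phi\cos\phi}{2\sin^3\phi}.$$
In the last quotient, the numerator and denominator vanish at $0$, and the ratio of their derivatives is the increasing function $\phi/(3\sin2\phi)$. So the quotient is increasing. Its value at $\pi/6$ is $2-\pi/\sqrt3<0.187$. ♦

Set $P_m=2\pi\mu+4m\big(\psi(\rho_1)+\psi(\rho_2)\big)$. By (6.2) and Lemma 7.1,
$$P\le P_m+4m(0.187)S.$$
If $P>P_m$, then $P+P_m\le12$. So in every case
$$P^2-P_m^2\le48m(0.187)S\le\pi c_mS,$$
where the last inequality holds because $c_1\ge5$ and $c_2\ge5.8$. Thus $A\le P_m^2/c_m+\pi S$, and
$$\delta\ge2\pi(1+\rho_2^2)-P_m^2/c_m.\tag{7.2}$$

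By (3.2), $\arctan(\rho_1/\mu)=\theta$ and $\arctan(\rho_2/\mu)=\frac\pi2-2\theta$. Therefore
$$P_1=\frac2{\sin\theta}+4\theta\cos\theta,\qquad P_2=\frac4{\sin\theta}-(2\pi-8\theta)\cos\theta.$$
Put $x=\cos2\theta\in[0,\frac12]$. Multiplying (7.2) by $\sin^22\theta$ gives $\delta\sin^22\theta\ge w_m(n,x)$, where
$$w_1(n,x)=\pi(2-x^2+x^3)-\frac8n(1+x)\Big(1+\tfrac12\sqrt{1-x^2}\,\arccos x\Big)^2,$$
$$w_2(n,x)=\pi(2-x^2+x^3)-\frac{32}{c_2}(1+x)\Big(1-\tfrac12\sqrt{1-x^2}\,\arcsin x\Big)^2.$$
By Proposition 4.3, it remains to check that $w_m(n,x)$ satisfies (7.1) for $0\le x\le\frac12$.

### 7.3. Proof when $m=1$

The function $\sqrt{1-x^2}\arccos x$ has derivative $-1-2\theta\cot2\theta$, which decreases as $x$ increases. So the function is concave. At $x=\frac13$ its value is $1.1605\ldots$ and its derivative is $-1.4352\ldots$. Comparison with the tangent line there gives
$$1+\tfrac12\sqrt{1-x^2}\,\arccos x\le1.82-0.717x.$$
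Substituting and expanding, we obtain
$$w_1(5,x)\ge0.98-1.125x+0.2x^2+2.3x^3.$$
The minimum of $2.3x^3-1.125x$ for $x\ge0$ is $-0.3028\ldots$. Hence $w_1(5,x)\ge0.677$.

Since $x^2-x^3\le\frac18$ on $[0,\frac12]$, we also have
$$w_1(6,x)=\frac\pi6(2-x^2+x^3)+\frac56\,w_1(5,x)\ge\frac{5\pi}{16}+\frac56(0.677)>1.54>2\pi-4.8.$$
Thus (7.1) holds. ♦

### 7.4. Proof when $m=2$

Let $g(x)=\sqrt{1-x^2}\arcsin x$. Since $g'(x)=1-x\arcsin x/\sqrt{1-x^2}$, the power series of $x-g(x)$ has non-negative coefficients and begins with $x^3/3$. So $(x-g(x))/x^3$ is increasing. Its value at $\frac12$ is $0.372\ldots$, and hence $g(x)\ge x-\frac38x^3$ on $[0,\frac12]$. It follows that
$$\begin{aligned}(1+x)\big(1-\tfrac12g(x)\big)^2&\le(1+x)\big(1-\tfrac12x+\tfrac3{16}x^3\big)^2\\&=1-\tfrac34x^2+\tfrac58x^3+\tfrac3{16}x^4(1-x)+\tfrac9{256}x^6(1+x)\\&\le1-\tfrac34(x^2-x^3).\end{aligned}$$
The last step holds because the final two terms of the middle line have sum at most $x^3/8$. Therefore
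$$w_2(n,x)\ge2\pi-\frac{32}{c_2}+\Big(\frac{24}{c_2}-\pi\Big)(x^2-x^3)\ge2\pi-\frac{32}{c_2},$$
since $24/c_2\ge3.6>\pi$.

For $n=6$ we have $c_2=20/3$, and the right side is $2\pi-4.8$. For $n=5$ we have $c_2=5.8$, and the right side exceeds $0.76$. Thus (7.1) holds, and the proof of Theorem 2.1 is complete. ♦
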